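\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb, enumerate, fullpage, framed}
\usepackage{algorithmicx, algpseudocode}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\MST}{MST}
\DeclareMathOperator{\hub}{hub}

\title{Approximate metric spanning trees and tours\\ in a constant number of parallel rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the massively parallel computation (MPC) model, an input on $n$ points is
spread over machines with $n^\delta$ words of memory each, and the cost of an
algorithm is its number of communication rounds. For this model, we compute a
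$(1+\epsilon)$-approximate minimum spanning tree of an arbitrary metric in
$O(\log(1/\epsilon))$ rounds, with total memory linear in the size of the
distance matrix. The best previous bound was $O(\log(1/\epsilon)+\log\log n)$,
and no constant-round algorithm was known for any constant approximation ratio.
Our bound is optimal under the one-versus-two-cycles conjecture.

We also treat points in high-dimensional Euclidean space, where no distance
matrix is given. For all fixed $c>1$ and $\rho>1/c^2$ we obtain a
$c$-approximate tree in $O(1)$ rounds, using $O(n^{1+\rho})$ memory beyond the
input. Both algorithms also produce traveling salesman tours, at twice the
approximation ratio.

The algorithms are built on the super-node and leader scheme that Campagna, Guo
and Rubinfeld used for local reconstruction of connectivity. The main new step
is a constant-round election after which every node sees a leader or a
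super-node, and the expected cost of joining all leaders to super-nodes is
within a constant factor of the optimal tree.
\end{abstract}

\section{Introduction}

Consider $n$ points in a metric space, far too many to store on one machine, which
we would like to join by a short tree. The data is divided among machines that
hold $n^\delta$ words each, for a small constant $\delta$, and that exchange
messages in synchronous rounds. Bor\r{u}vka's algorithm finds a minimum spanning
tree (MST) in $O(\log n)$ rounds. For general weighted graphs this is believed to
be optimal: the \emph{one-versus-two-cycles conjecture} asserts that
$\Omega(\log n)$ rounds are needed even to tell one cycle from two. In a metric,
however, any two points may be joined directly. An approximation algorithm can
therefore give up on a connection that takes too long to find, and pay for a
longer edge in its place.

In this paper we determine how many rounds such an algorithm needs. Andoni,
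Nikolov, Onak and Yaroslavtsev~\cite{ANOY14} showed that a constant number
suffices in Euclidean space of constant dimension. For high
dimension~\cite{JMNZ24} and for general metrics~\cite{ABJ25}, the known
algorithms with a constant ratio take at least $\log\log n$ rounds. These works
leave open whether the ratio and the number of rounds can both be constant. We
show that they can, in both settings.

\paragraph{Our results.}
For every fixed $\delta>0$ we obtain the following randomized algorithms.
\begin{itemize}
\item
Given the distance matrix of any metric, we find a $(1+\epsilon)$-approximate MST
in $O(\log(1/\epsilon))$ rounds with $O(n^2)$ total memory. This matches the
conditional lower bound of~\cite{ABJ25}.
\item
Given $n$ points in $\mathbb{R}^D$, we find a $c$-approximate MST in $O(1)$ rounds
with $O(nD+n^{1+\rho})$ total memory, for any fixed $c>1$ and $\rho>1/c^2$. In
particular, every ratio above $1$ is attained with truly subquadratic memory.
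\item
With the same resources we find traveling salesman tours with ratios $2+\epsilon$
and $2c$ respectively.
\end{itemize}

\paragraph{Our approach.}
Campagna, Guo and Rubinfeld~\cite{CGR12} repair a disconnected graph without
computing its components. Each vertex makes a search of limited size and becomes
a \emph{leader} if its random rank is the lowest that it sees. Each leader then
receives an edge to one of a set of designated \emph{super-nodes}. The resulting
graph is connected, and few edges are wasted, because leaders are rare in large
components.

We apply this scheme to the unknown MST. The super-nodes are a random sample of
the points, and the \emph{price} of a point is, roughly, its distance to the
sample. Few points are closer to it than the sample is, so one machine can fetch
all of them at once and trace the MST among them. Thus a point with a high price
can see a proportionally long piece of the MST, however many edges that piece
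has, and this piece can pay for a leader.

The election rule has to change, though. A limited search need not contain a
vertex that is lowest in its \emph{own} search, so a vertex may not see any
leader. This is harmless for connectivity, but we must output a tree, and so we
need groups that each know their one leader. We elect the vertices at which the
traced forest splits into three long branches, and every vertex that has the lowest rank
on \emph{some} sufficiently long unbranched path. The total price of the leaders is then $O(\MST)$
in expectation. A factor of $\log n$ at this point would cost $\log\log n$ rounds
to remove. With a constant factor, $O(\log(1/\epsilon))$ Bor\r{u}vka phases bring
the price down to $\epsilon\cdot\MST$, and the surviving leaders connect to
super-nodes. Each such stage reduces the number of components by a polynomial
factor, so a constant number of stages suffices.

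\paragraph{Related work.}
The closest work is that of Azarmehr, Behnezhad, Jayaram, {\L}\k{a}cki, Mirrokni
and Zhong~\cite{ABJ25}. They compute a $(1+\epsilon)$-approximate metric MST in
$O(\log(1/\epsilon)+\log\log n)$ rounds, and prove that $\Omega(\log(1/\epsilon))$
rounds are necessary under the one-versus-two-cycles conjecture. Earlier, Jayaram,
Mirrokni, Narayanan and Zhong~\cite{JMNZ24} obtained a large constant ratio for
Euclidean trees and tours in $\widetilde O(\log\log n)$ rounds. To our knowledge
these are the best previous bounds. Constant-round algorithms based on tree
embeddings lose at least a logarithmic factor~\cite{CJLW22,AAH23}. In the query
model one can estimate the \emph{cost} of a metric MST~\cite{CS09}, and of a tour
within a factor below $2$~\cite{AB26}, from a small part of the matrix, but those
algorithms do not produce a tree or a tour.

Besides the scheme of~\cite{CGR12}, we borrow several standard tools. Our nested
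samples and their balls are those of Thorup and Zwick~\cite{TZ05}. Truncated runs
of Prim's algorithm were used in an adaptive variant of MPC in~\cite{BDE20}.
Selecting the minimum of every window along a path is the winnowing rule
of~\cite{SWA03}, and merging by coin flips is random mating~\cite{MR85}. The use
of locality-sensitive hashing to sparsify a point set follows~\cite{HIS13,JMNZ24}.

\paragraph{Organization.}
Section~\ref{s:prelim} defines the model and the notion of a cover, which lets us
treat both kinds of input together. Section~\ref{s:results} states the theorems.
Section~\ref{s:super} chooses the super-nodes, Section~\ref{s:elect} elects the
leaders, and Section~\ref{s:merge} assembles the tree. Tours and Euclidean inputs
are handled in Sections~\ref{s:tour} and~\ref{s:euclid}.

\section{Preliminaries}\label{s:prelim}

Let $d$ be a metric on $V=\{1,\dots,n\}$, with distinct points at positive
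distance. An edge $uv$ always has length $d(u,v)$, and $w(F)$ is the total length
of an edge set $F$. We write $\MST(G)$ for the minimum length of a spanning tree
of a connected graph $G$, and $\MST$ when $G$ is the complete graph on $V$. Ties
between edges are broken by their endpoints in $V$, also after contraction. Hence
minimum spanning trees are unique, and they satisfy the \emph{cut rule}: the
shortest edge leaving a set of nodes belongs to the minimum spanning tree.

\subsection{Massively parallel computation}

Fix $\delta\in(0,1)$. Each machine has $O(n^\delta)$ words of memory, where a word
holds an identifier or a real number. In a round, each machine computes on its own
data and then sends and receives $O(n^\delta)$ words. The \emph{total memory} is
the sum over all machines. Input and output are distributed among the machines.
Hidden constants may depend on $\delta$ and on the other parameters that we call
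fixed, but not on $n$ or $\epsilon$.

\begin{fact}[\cite{GSZ11}]\label{f:sort}
Sorting and prefix sums on $N\le n^{O(1)}$ records take $O(1)$ rounds and $O(N)$
total memory.
\end{fact}

As usual, this lets us do the following in $O(1)$ rounds, with memory linear in
the size of the input and output: remove duplicates; find the sum, or the $k$
smallest, of the values with each key; answer a batch of lookups by key; and move
all records with a given key to one machine, provided that they fit.

\subsection{Covers}

\begin{defn}
A \emph{$c$-cover}, for $c\ge1$, is a family $\cB$ of subsets of $V$, called
\emph{buckets}, each with a designated member called its \emph{center}, such that
the following holds. For all $u\ne v$, some bucket contains $u$ and $v$ and has
all its points within distance $c\cdot d(u,v)$ of its center. The \emph{size} of
the cover is $\sum_{B\in\cB}|B|$. Its \emph{graph} joins the center of each bucket
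to the other members.
\end{defn}

A cover has size at most $n^{O(1)}$ and is stored as one record, of at most
polylogarithmic length, for each member of each bucket. We require that the
distance between two members of a bucket be computable from their records. For
example, a distance matrix is a $1$-cover whose buckets are the pairs of points.

\begin{lemma}\label{l:cover}
The graph $G$ of a $c$-cover is connected, and $\MST(G)\le c\cdot\MST$.
\end{lemma}
\begin{proof}
Let $\kappa(r)$ and $\kappa_G(r)$ count the components formed by the edges of
length at most $r$ in the complete graph and in $G$. If $d(u,v)\le r$, then $u$ and
$v$ are connected through a center by edges of $G$ of length at most $cr$. So $G$
is connected and $\kappa_G(cr)\le\kappa(r)$. By Kruskal's algorithm,
$\MST(G)=\int_0^\infty(\kappa_G(r)-1)\,dr\le c\int_0^\infty(\kappa(r)-1)\,dr=c\cdot\MST$.
\end{proof}

\section{Spanning trees and tours in few rounds}\label{s:results}

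Our main theorem turns any cover into a short spanning tree of $V$. The tree may
use edges outside the graph of the cover. Every algorithm below succeeds with
probability $1-O(1/n)$.

\begin{theorem}\label{t:main}
Fix $\delta,\gamma\in(0,1)$, and let $0<\epsilon\le1/2$. Given a $c$-cover of size
$m$, a spanning tree of length at most $(1+\epsilon)c\cdot\MST$ can be computed in
$O(\log(c/\epsilon))$ rounds with $O(mn^\gamma)$ total memory.
\end{theorem}

It specializes to our two settings as follows.

\begin{theorem}\label{t:metric}
Fix $\delta\in(0,1)$, and let $0<\epsilon\le1/2$. Given the distance matrix of a
metric, a spanning tree of length at most $(1+\epsilon)\MST$ can be computed in
$O(\log(1/\epsilon))$ rounds with $O(n^2)$ total memory.
\end{theorem}

\begin{theorem}\label{t:euclid}
Fix $\delta\in(0,1)$, $c>1$ and $\rho>1/c^2$. Given $n$ distinct points in
$\mathbb{R}^D$, where $D\le n^{\delta/2}$ and the coordinates are $O(\log n)$-bit
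integers, a Euclidean spanning tree of length at most $c\cdot\MST$ can be computed
in $O(1)$ rounds with $O(nD+n^{1+\rho})$ total memory.
\end{theorem}

\begin{theorem}\label{t:tour}
Within the same bounds, the algorithm of Theorem~\ref{t:main} or~\ref{t:metric}
can also number the points $1,\dots,n$ so that the tour in this order is at most
twice as long as the computed tree.
\end{theorem}

Every tour has length at least $\MST$. Since Theorem~\ref{t:euclid} is proved by
running the algorithm of Theorem~\ref{t:main}, we get the following.

\begin{cor}\label{c:tour}
A $(2+\epsilon)$-approximate metric tour can be computed within the bounds of
Theorem~\ref{t:metric}, and a $2c$-approximate Euclidean tour within the bounds
of Theorem~\ref{t:euclid}.
\end{cor}

In Sections~\ref{s:super}--\ref{s:tour} we fix a $c$-cover $\cB$, assume that $n$
is sufficiently large, and set
\[
b=2c,\qquad \eta=\min\{\delta,\gamma\}/4,\qquad K=\lceil n^\eta\rceil,\qquad
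k=\lceil 3K\ln n\rceil,\qquad h=\lceil 2/\eta\rceil .
\]
Note that $h$ is a constant and that $O(k^2)$ records fit on one machine. Also,
any $u\ne v$ lie in a common bucket of diameter at most $b\cdot d(u,v)$.

\section{Choosing the super-nodes}\label{s:super}

This section contains the only part of the algorithm that looks at whole buckets.
Afterwards we use only its output and the graph of the cover.

\subsection{High level description}

We draw nested samples $V=R_0\supseteq R_1\supseteq\dots\supseteq R_h$. The points
of $R_{i+1}$ are the super-nodes of stage $i$. Every other point $x$ of $R_i$ finds
a nearby super-node, its \emph{hub}, and the distance to it is the \emph{price}
$t(x)$. A ball around $x$ whose radius is a small enough fraction of the price
contains no super-node. It therefore holds few points of $R_i$, and $x$ can list
them all.

\subsection{Algorithm}

\begin{framed}
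\begin{algorithmic}
\Procedure{SuperNodes}{$\cB$}
\State $R_0\gets V$
\For{$i=0,\dots,h-1$}
 \State $R_{i+1}\gets$ the point $1$, and each other point of $R_i$ independently with probability $1/K$
 \State Each bucket that meets $R_{i+1}$ nominates one of its members in $R_{i+1}$
 \State Each bucket with at most $k$ members in $R_i$ lists all pairs of these members
 \ForAll{$x\in R_i\setminus R_{i+1}$}
  \State $\hub(x)\gets$ the nearest nominee of a bucket containing $x$
  \State $t(x)\gets d(x,\hub(x))$
  \State $N(x)\gets\{x\}\cup\{y: xy \text{ is listed and } d(x,y)\le t(x)/(2b^2)\}$
 \EndFor
\EndFor
\EndProcedure
\end{algorithmic}
\end{framed}

By Fact~\ref{f:sort}, the procedure takes $O(1)$ rounds and stores
$O(\sum_B|B|\min\{|B|,k\})$ records.

\begin{lemma}\label{l:super}
With probability $1-O(1/n)$ we have $R_h=\{1\}$, and the following hold for all
$i<h$ and $x\in R_i\setminus R_{i+1}$.
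\begin{enumerate}[(a)]
\item $N(x)$ consists of all points of $R_i$ within distance $t(x)/(2b^2)$ of $x$.
\item $|N(x)|\le k$ and $N(x)\cap R_{i+1}=\emptyset$.
\item $t(y)\le b\,(t(x)+d(x,y))$ for all $y\in R_i\setminus R_{i+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The expected size of $R_h\setminus\{1\}$ is at most $n/K^h\le1/n$, which gives the
first claim. Let $f(x)=d(x,R_{i+1})$. Given $R_i$, the probability that $R_{i+1}$
misses the $k$ points of $R_i$ nearest to $x$ is at most $(1-1/K)^k\le n^{-3}$. By
a union bound, we may assume for all $i$ and $x$ that fewer than $k$ points of
$R_i$ are at distance less than $f(x)$ from $x$.

The point $x$ and its nearest point in $R_{i+1}$ share a bucket of diameter at most
$bf(x)$, and this bucket has a nominee. Hence
\[
f(x)\le t(x)\le bf(x).
\]
Part (c) follows, since $t(y)\le bf(y)\le b(f(x)+d(x,y))$. Also
$t(x)/(2b^2)\le f(x)/(2b)<f(x)$, which gives (b). For (a), let $y\in R_i$ satisfy
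$0<d(x,y)\le t(x)/(2b^2)$. Then $x$ and $y$ share a bucket of diameter at most
$f(x)/2$. This bucket has fewer than $k$ members in $R_i$, so it lists the pair $xy$.
\end{proof}

From now on we fix an outcome for which the lemma holds.

\section{Electing leaders}\label{s:elect}

We now describe the first half of a stage, which takes $O(1)$ rounds. After some
notation and an overview, we give the procedure. We then show that it can be
carried out locally and that its leaders are cheap.

\subsection{Preliminaries}

Let $G$ be a connected graph on $V$; in our application it is the graph of the
cover or a subgraph with the same MST. Stage $i$ starts from a forest $F_i$ on $V$
in which each tree contains exactly one point of $R_i$, and each point of $V$ is
labeled with that point of its tree. Initially $F_0$ has no edges.

Contracting the trees of $F_i$ in $G$ gives a graph $G_i$, whose \emph{nodes} we
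identify with the points of $R_i$. Among parallel edges only the shortest is kept,
and each edge remembers its endpoints in $V$. Let $T_i$ be the minimum spanning
tree of $G_i$, and put
\[
\Phi_i=w(F_i)+w(T_i).
\]
This is the length of the best completion of $F_i$ by edges of $G$. The algorithm
does not know $T_i$.

\begin{defn}
A \emph{grouping} is a set of edges of $T_i$, whose components on $R_i$ are called
\emph{groups}, such that no group contains two super-nodes. A group with no
super-node is \emph{free}, and one of its nodes is designated as its \emph{leader}.
Each node is labeled with the super-node or leader of its group. The \emph{price}
of the grouping is the sum of $t(z)$ over its leaders $z$.
\end{defn}

The goal of the section is the following.

\begin{lemma}\label{l:elect}
In $O(1)$ rounds and $O(|E(G)|+nk^2)$ total memory, one can compute a grouping
whose expected price is at most $500\,b^4\Phi_i$.
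\end{lemma}

\subsection{High level description}

Each node $x$ that is not a super-node runs Prim's algorithm until it leaves
$N(x)$. Together these searches reveal a subforest of $T_i$. Its components may be
very large and deep, so we have to cut them into pieces that can be labeled at once.

We measure the length of the forest at each node in units proportional to the
price of that node. With this normalization, a node sees every path of bounded
size that starts from it, and a path of size $1$ can pay for one leader. A node
that is large on its own pays for itself. Among the remaining nodes, one with
three long branches is paid for by one of those branches. What is left, apart from
short side branches, is a collection of paths, on which we use random ranks.

\subsection{Algorithm}

Let $A$ be the set of all edges found by the searches. By the cut rule,
$A\subseteq T_i$. The \emph{mass} $\mu(x)$ of a node is the length of its tree in
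$F_i$ plus the lengths of the edges of $A$ at $x$. Thus
\begin{equation}\label{e:mass}
\sum_{x\in R_i}\mu(x)\le2\Phi_i .
\end{equation}
The \emph{size} of a node $x\notin R_{i+1}$ is
\[
s(x)=C\mu(x)/t(x),\qquad\text{where } C=50b^3 .
\]
It is positive, because the search from $x$ finds an edge at $x$. The mass and the
size of a path are the sums over its nodes.

\begin{defn}
A node $x\notin R_{i+1}$ is \emph{heavy} if $s(x)\ge1$ and \emph{light} otherwise.
An \emph{anchor} is a heavy node or a super-node. Let $L$ be the forest that $A$
induces on the light nodes. A neighbor $y$ of $x$ in $L$ is \emph{long for $x$} if
some path in $L$ of size at least $1$ starts at $y$ and avoids $x$. A light node is
a \emph{link} if it has exactly two long neighbors, and a \emph{fork} if it has at
least three.
\end{defn}

For $x$ and $z$ in the same tree of $L$, let $\Delta(x,z)$ be the size of the path
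from $x$ to $z$, not counting $z$.

\begin{framed}
\begin{algorithmic}[1]
\Procedure{Elect}{$G_i$}
\State Each $x\notin R_{i+1}$ runs Prim's algorithm from $x$ until it adds a node outside $N(x)$
\State Compute $A$, the sizes, the links and the forks
\State Each light $x$ draws an independent exponential \emph{rank} with rate $s(x)$
\State A link is a \emph{winner} if it has the lowest rank on some path of links of size at least $1$
\State The \emph{seeds} are the forks, the winners, and the light nodes adjacent in $A$ to an anchor
\State Each light $x$ picks the seed $\sigma(x)$ minimizing $\Delta(x,\cdot)$, with ties broken by identifier
\State For each seed $z$, take the edges of $L$ within its \emph{cell} $\sigma^{-1}(z)$
\State Each seed adjacent to an anchor takes one edge of $A$ to an anchor
\State The leaders are the heavy nodes and the seeds not adjacent to an anchor
\EndProcedure
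\end{algorithmic}
\end{framed}

\subsection{Analysis}

The first lemma says that paths of bounded size are visible from their ends, and
that prices vary little along them.

\begin{lemma}\label{l:see}
Let $P$ be a path in $L$ of size at most $10$ that starts at $x$. Then all nodes
of $P$ lie in $N(x)$. The prices of any two nodes of $P$ differ by a factor of at
most $2b$.
\end{lemma}
\begin{proof}
Let $\lambda$ be the largest value of $d(x,y)$ over the nodes $y$ of $P$. The edges
of $P$, together with the trees of $F_i$ at its nodes, form a connected graph on a
subset of $V$ whose length is at most $\mu(P)$. So $\lambda\le\mu(P)$ by the
triangle inequality. By Lemma~\ref{l:super}(c),
\[
\lambda\le\sum_{y\in P}\frac{s(y)t(y)}{C}
\le\frac{10\,b\,(t(x)+\lambda)}{C}=\frac{t(x)+\lambda}{5b^2}.
\]
Hence $\lambda\le t(x)/(4b^2)$, and $P$ lies in $N(x)$ by Lemma~\ref{l:super}(a).
Moreover $t(y)\le b(t(x)+\lambda)\le2b\,t(x)$ for every $y$ on $P$. Applying this to
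the subpath between any two nodes, in both directions, gives the second claim.
\end{proof}

The next lemma holds for every choice of distinct ranks.

\begin{lemma}\label{l:near}
Every light node $x$ has a seed $z$ with $\Delta(x,z)<6$.
\end{lemma}
\begin{proof}
The search from $x$ ends outside $N(x)$, so $A$ contains a path from $x$ to a node
outside $N(x)$. Let $P$ be its longest initial segment of light nodes. Suppose that
$s(P)<5$. Then $P$ lies in $N(x)$ by Lemma~\ref{l:see}, so it is not the whole
path. Its last node is adjacent to an anchor and is therefore a seed.

Otherwise, let $P'$ be the shortest initial segment of $P$ of size at least $5$.
Light nodes have size below $1$, so $s(P')<6$. Remove from $P'$ its shortest prefix
of size at least $1$ and its shortest suffix of size at least $1$. Each has size
below $2$, so the remaining path $P''$ has size above $1$. For each node of $P''$,
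both of its neighbors on $P'$ are long. Thus either $P''$ contains a fork, or it is
a path of links and its node of lowest rank is a winner.
\end{proof}

\begin{lemma}\label{l:cell}
The cell of a seed $z$ is a subtree of $L$ that contains $z$ and has at most $k$ nodes.
\end{lemma}
\begin{proof}
Sizes are positive, so each seed picks itself. Let $x\ne z$ have $\sigma(x)=z$, and
let $y$ follow $x$ on the path to $z$. Then $\Delta(x,z)=s(x)+\Delta(y,z)$, while
$\Delta(x,z')\le s(x)+\Delta(y,z')$ for every seed $z'$ in the same tree. If $y$
preferred $z'$ to $z$, then so would $x$. Hence $\sigma(y)=z$, and the cell is
connected. By Lemma~\ref{l:near}, the path from $z$ to any node of the cell has size
below $7$. So the cell lies in $N(z)$, which has at most $k$ nodes.
\end{proof}

We now bound the price of the forks and of the winners.

\begin{lemma}\label{l:fork}
The total price of the forks is at most $2bC\sum_x\mu(x)$.
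\end{lemma}
\begin{proof}
We use a long-path decomposition (see~\cite{BF04}). Root each tree of $L$
arbitrarily. The \emph{height} of a node is the largest size of a downward path
starting from it. Each node with children \emph{prefers} one child of greatest
height. The edges to preferred children partition the nodes into downward paths,
and the size of each such path is the height of its top node.

A fork $x$ has at least two long neighbors among its children, so one of them is
not preferred. This child is the top node of a path of the partition with size at
least $1$. Let $P_x$ be the shortest initial segment of that path with size at
least $1$. Different forks get disjoint paths $P_x$. The path formed by $x$ and
$P_x$ has size below $3$, so Lemma~\ref{l:see} gives $t(y)\ge t(x)/(2b)$ for all
$y\in P_x$. Therefore
\[
1\le s(P_x)=\sum_{y\in P_x}\frac{C\mu(y)}{t(y)}\le\frac{2bC\,\mu(P_x)}{t(x)} .
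\]
Multiply by $t(x)$ and sum over the forks.
\end{proof}

\begin{lemma}\label{l:winner}
The expected total price of the winners is at most $4C\sum_x\mu(x)$.
\end{lemma}
\begin{proof}
Let $x$ and $y$ be adjacent links. Then $y$ has a long neighbor other than $x$, and
so $y$ is long for $x$. It follows that a link is adjacent to at most two links,
that is, the links induce disjoint paths. These paths do not depend on the ranks.

If $x$ is a winner, then it has the lowest rank on a path of links that starts at
$x$ and has size at least $1/2$. There are at most two minimal paths $P$ of this
kind, one in each direction. Since the ranks are independent exponentials, $x$ is
lowest on $P$ with probability $s(x)/s(P)\le2s(x)$. Hence $x$ wins with probability
at most $4s(x)$, and it contributes at most $4s(x)t(x)=4C\mu(x)$ in expectation.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:elect}]
All edges taken by \textsc{Elect} lie in $A\subseteq T_i$. By Lemma~\ref{l:cell},
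each group is either an anchor with some cells attached, or a single cell whose
seed is a leader. So the output is a grouping. Every leader is a heavy node, a fork
or a winner, and a heavy node has $t(x)\le C\mu(x)$. By Lemmas~\ref{l:fork}
and~\ref{l:winner}, inequality~\eqref{e:mass} and $b\ge2$, the expected price is at most
\[
(1+2b+4)\,C\cdot2\Phi_i\le10bC\,\Phi_i=500\,b^4\Phi_i .
\]

It remains to implement the procedure. By sorting, we build $G_i$ and find the $k$
shortest edges at every node. Each $x\notin R_{i+1}$ fetches these lists for all
nodes of $N(x)$, which is at most $k^2$ records. Until the search from $x$ stops,
its current set lies in $N(x)$ and has at most $k$ nodes. So the shortest edge from
any of its nodes to the outside is on the list of that node, and the whole search
runs on one machine. Masses, sizes and adjacency to anchors are then found by
sorting $A$.

Next, each light $x$ looks up which nodes of $N(x)$ are light, their sizes, and
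which pairs of them are edges of $A$. By Lemma~\ref{l:see}, it now knows every path
in $L$ from $x$ of size at most $10$. This is enough to decide whether $x$ is a link
or a fork, since a long neighbor has a witnessing path of size below $2$. A second
lookup gives $x$ the ranks and the links in $N(x)$. This decides whether $x$ is a
winner, since any witnessing path can be shortened to one that still contains $x$
and has size in $[1,2)$. A third lookup gives $x$ the seeds in $N(x)$, which
determines $\sigma(x)$ by Lemma~\ref{l:near}. Finally, $x$ takes the first edge of
its path to $\sigma(x)$, if $x\neq\sigma(x)$, and looks up its group label at
$\sigma(x)$. Each step takes $O(1)$ rounds and $O(k^2)$ words per node.
\end{proof}

\section{Building the spanning tree}\label{s:merge}

Here we complete a stage and prove Theorems~\ref{t:main} and~\ref{t:metric}.

\subsection{High level description}

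Joining every leader to its hub right away would already give a constant
approximation. To reach $1+\epsilon$, we first let the free groups merge along
further edges of $T_i$. A merging phase dismisses each leader with constant
probability, whatever its price, so the expected price falls geometrically.

\subsection{Algorithm}

Let $q=\lceil\log_{4/3}(2000\,b^4h/\epsilon)\rceil$, so that $q=O(\log(c/\epsilon))$.

\begin{framed}
\begin{algorithmic}
\Procedure{Stage}{$F_i$}
\State Compute a grouping with \textsc{Elect}$(G_i)$
\For{$j=1,\dots,q$}
 \State Mark each free group as \emph{mobile} independently with probability $1/2$
 \ForAll{mobile groups $X$, in parallel}
  \State Find the shortest edge $e$ of $G_i$ leaving $X$, and the group $Y$ at its other end
  \State If $Y$ is not mobile, add $e$ to the grouping and give $X$ the label of $Y$
 \EndFor
\EndFor
\State $H_i\gets$ the edges $(z,\hub(z))$ for all remaining leaders $z$
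\State \Return $F_{i+1}=F_i\cup\{\text{edges of the grouping}\}\cup H_i$
\EndProcedure
\end{algorithmic}
\end{framed}

Each phase takes $O(1)$ rounds and $O(|E(G)|)$ memory by Fact~\ref{f:sort}.

\begin{lemma}\label{l:stage}
$F_{i+1}$ is a forest in which each tree contains exactly one point of $R_{i+1}$.
Moreover,
\[
\Phi_{i+1}\le\Phi_i+w(H_i)\qquad\text{and}\qquad
\E[\,w(H_i)\mid F_i\,]\le\frac{\epsilon}{4h}\,\Phi_i .
\]
\end{lemma}
\begin{proof}
By the cut rule, every edge added in a phase belongs to $T_i$. A group that contains
a super-node is never mobile, and in each phase the mobile groups attach only to
groups that are not mobile. So no two super-nodes ever share a group, and we have a
grouping throughout. At the end, $H_i$ attaches each free group by one edge to a
group with a super-node. This proves the first claim.

The edges of $T_i$ outside the final grouping connect the groups, and hence the
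trees of $F_{i+1}$. So their length is at least $w(T_{i+1})$, which gives
$\Phi_{i+1}\le\Phi_i+w(H_i)$.

In a phase, a free group $X$ is mobile while its target $Y$ is not with probability
at least $1/4$, and then the leader of $X$ is dismissed. No new leaders are created.
Thus each phase multiplies the expected price by at most $3/4$. The final price is
$w(H_i)$, so by Lemma~\ref{l:elect} its expectation is at most
$500\,b^4(3/4)^q\Phi_i\le\epsilon\Phi_i/(4h)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $G$ be the graph of the cover. Run \textsc{SuperNodes}, and then stages
$0,\dots,h-1$. Since $R_h=\{1\}$, the forest $F_h$ is a spanning tree and
$w(F_h)=\Phi_h$.

Put $\Psi_i=\MST(G)+\sum_{j<i}w(H_j)$. We have $\Phi_0=\MST(G)$, so
Lemma~\ref{l:stage} gives $\Phi_i\le\Psi_i$ and
$\E\Psi_{i+1}\le(1+\epsilon/(4h))\,\E\Psi_i$. Hence
\[
\E\Psi_h\le e^{\epsilon/4}\MST(G)\le(1+\epsilon/2)\MST(G).
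\]
By Markov's inequality for the nonnegative variable $\Psi_h-\MST(G)$, we get
$w(F_h)\le(1+\epsilon)\MST(G)$ with probability at least $1/2$. We run
$\lceil\log_2n\rceil$ independent copies of the stages in parallel, all using the
same output of \textsc{SuperNodes}, and return the shortest tree. With probability
$1-O(1/n)$ its length is at most $(1+\epsilon)\MST(G)$, and Lemma~\ref{l:cover}
gives the claimed ratio.

The number of rounds is $O(hq)=O(\log(c/\epsilon))$. The number of records stored is
\begin{equation}\label{e:memory}
O\Big(\sum_{B\in\cB}|B|\min\{|B|,k\}+\big(|E(G)|+nk^2\big)\log n\Big).
\end{equation}
Since $n\le m$, $|E(G)|\le m$ and $k=O(n^{\gamma/4}\log n)$, these occupy
$O(mn^\gamma)$ words.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:metric}]
Use the $1$-cover by pairs, with $\gamma=1/2$. Its records have $O(1)$ words, and
the first term of~\eqref{e:memory} is $O(n^2)$. To bound the second term, we thin
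out the complete graph as in~\cite{KSV10} before running the stages. Split $V$ into
blocks of at most $k$ points. For each pair of blocks, one machine computes the MST
of their union, and we let $G$ be the union of these trees. This takes $O(1)$ rounds
and $O(n^2)$ memory. An edge of the MST of $V$ is never the longest edge of a cycle,
so it is kept by every machine that sees it. Thus $\MST(G)=\MST$, and
$|E(G)|=O(n^2/k)$. Now~\eqref{e:memory} is $O(n^2)$.
\end{proof}

\section{Building the tour}\label{s:tour}

We turn to Theorem~\ref{t:tour}. The tree may be too deep to traverse after it has
been built. As in~\cite{JMNZ24}, we instead follow the order in which its pieces
were merged.

\subsection{High level description}

For each current component we keep a tour of its points, stored as a position for
each point. When components merge, we splice their tours at the connecting edges.
Every merge in our algorithm has one of two simple shapes, and for these shapes the
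new positions can be found by sorting.

\subsection{Algorithm}

\begin{lemma}\label{l:splice}
Suppose that $V$ is partitioned into parts, each with a tour. Let $J$ be a set of
edges that forms a forest on the parts, in which every tree is a star or has at most
$k$ parts. In $O(1)$ rounds and $O(n)$ memory one can compute a tour for each tree of
this forest, so that the total length of the tours grows by at most $2w(J)$.
\end{lemma}
\begin{proof}
Root each tree, at its center if it is a star, and process its edges from the bottom
up. For an edge $uv$ with $v$ in the child, rotate the current tour of the child so
that it starts at $v$, and insert it immediately after $u$. Let $u^+$ be the
successor of $u$ and $v^-$ the predecessor of $v$ before this operation. It replaces
$uu^+$ and $v^-v$ by $uv$ and $v^-u^+$. Since
$d(v^-,u^+)\le d(v^-,v)+d(v,u)+d(u,u^+)$, the length grows by at most $2d(u,v)$.

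For a star, all insertions are made by one sort. A point of the center gets the key
$(\text{its position},0,0)$. A point of a leaf attached by $uv$ gets the key
$(\text{position of }u,\ v,\ \text{its offset from }v)$.

For a tree with $p\le k$ parts, cut each old tour just before and just after every
endpoint of an edge of $J$. This gives $O(p)$ segments, which the insertions only
reorder. One machine collects the edges and the positions of their endpoints, and
computes the final order of the segments. The points are then sorted by segment and
by offset within the segment.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tour}]
Start with a tour of length zero on each point. A stage adds its edges in $q+3$
batches. The first batch forms the cells, which have at most $k$ nodes by
Lemma~\ref{l:cell}. The second attaches cells to anchors, the next $q$ attach mobile
groups to groups that are not mobile, and the last attaches free groups to the
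groups of their hubs. All batches but the first form stars. Applying
Lemma~\ref{l:splice} to every batch yields a tour of $V$ of length at most $2w(F_h)$.
\end{proof}

\section{Covers for Euclidean point sets}\label{s:euclid}

It remains to prove Theorem~\ref{t:euclid}, for which we need a small cover.

\subsection{Preliminaries}

We use two known results.

\begin{fact}[\cite{JL84}]\label{f:jl}
Fix $\alpha>0$. For any $n$ points in $\mathbb{R}^D$, a suitably scaled random
Gaussian linear map into $O(\log n)$ dimensions multiplies every pairwise distance
by a factor in $[1,1+\alpha]$, with probability $1-O(1/n)$.
\end{fact}

\begin{fact}[\cite{AI06}]\label{f:lsh}
Fix $c'>1$ and $\rho'>1/c'^2$. There are constants $p_1,p_2\in(0,1)$ with
$p_1\ge p_2^{\rho'}$ such that the following holds. For every $r>0$ there is a random
hash function on Euclidean space of dimension $O(\log n)$, stored and evaluated in
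polylogarithmic space, under which two points at distance at most $r$ collide with
probability at least $p_1$, and two points at distance more than $c'r$ collide with
probability at most $p_2$.
\end{fact}

\subsection{High level description}

We hash the points at every distance scale, often enough that each close pair
collides at least once. A hash class is almost a valid bucket, but it may contain a
few distant points. We pick a random center, keep the points near it as one bucket,
and pair each remaining point with every member of the class. The expected number of
these pairs is the number of ordered distant pairs that collide, which is small.

\subsection{Algorithm}

\begin{lemma}\label{l:lsh}
Fix $\alpha>0$, $c'>1$ and $\rho'>1/c'^2$. Given $n$ points in dimension $O(\log n)$
with distances between $1$ and $n^{O(1)}$, a $c'(1+\alpha)$-cover can be computed
with probability $1-O(1/n)$ in $O(1)$ rounds. Its size and the total memory are
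$n^{1+\rho'}\log^{O(1)}n$.
\end{lemma}
\begin{proof}
There are $O(\log n)$ relevant scales $r=(1+\alpha)^j$ with $j\ge0$. For each scale,
a \emph{table} partitions the points by the values of
$\ell=\lceil\ln n/\ln(1/p_2)\rceil$ independent functions from Fact~\ref{f:lsh}. A
pair at distance more than $c'r$ shares a class with probability at most $1/n$. A
pair at distance at most $r$ does so with probability at least
$p_1^\ell\ge(p_2/n)^{\rho'}$. With $O(n^{\rho'}\log n)$ tables per scale, with
probability $1-O(n^{-2})$ every pair shares a class in some table of the smallest
scale that is at least its distance.

In each class $X$ of each table, choose a uniformly random member $z$. Create the
bucket $\{x\in X:d(x,z)\le c'r\}$ with center $z$. For every $x\in X$ outside this
bucket and every other $y\in X$, create the bucket $\{x,y\}$. Suppose that $u,v\in X$
and $d(u,v)\le r\le(1+\alpha)d(u,v)$. Then either both points lie in the first bucket,
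or $\{u,v\}$ is itself a bucket. So we have a $c'(1+\alpha)$-cover. Each record
carries the coordinates of its point.

Given $X$, the expected number of its pair buckets is at most
\[
|X|\cdot\frac{1}{|X|}\cdot\big|\{(x,z)\in X^2:d(x,z)>c'r\}\big| .
\]
Summed over the classes of a table, this has expectation at most $n^2\cdot(1/n)=n$.
The expected size of the cover is therefore $O(n^{1+\rho'}\log^2n)$. The size can be
found by counting, before any pair bucket is written down. We make
$\lceil\log_2n\rceil$ independent attempts in parallel and write down only the
smallest cover. By Markov's inequality, it has at most twice the expected size with
probability $1-1/n$. All steps consist of hashing, sorting and prefix sums.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:euclid}]
We may assume $\rho<1$. Choose constants $\alpha\in(0,1/2]$, $c'>1$ and $\rho'$ such
that $c'(1+\alpha)^3\le c$ and $1/c'^2<\rho'<\rho$. The map of Fact~\ref{f:jl} takes
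$O(D\log n)$ words, so we can broadcast it and apply it to all points in $O(1)$ rounds
and $O(nD)$ memory. Apply Lemma~\ref{l:lsh} to the images, and then
Theorem~\ref{t:main} with $\epsilon=\alpha$ and $\gamma=(\rho-\rho')/2$. This takes
$O(1)$ rounds and $O(n^{1+\rho})$ further memory. The tree is within a factor
$c'(1+\alpha)^2$ of the MST of the images. The map shortens no edge and lengthens the
MST by a factor of at most $1+\alpha$, so the original length of the tree is at most
$c'(1+\alpha)^3\MST\le c\cdot\MST$. In the same way, the tour of Theorem~\ref{t:tour}
has original length at most $2c\cdot\MST$, as claimed in Corollary~\ref{c:tour}.
\end{proof}

\end{document}
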